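\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\Lg}{\mathsf L}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\title{\bf Halfspace Theorems for Self-Shrinkers without Properness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how far properness can be relaxed in the Halfspace Theorem for self-shrinkers. In $\R^3$ we find the exact growth exponent that replaces it:
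\begin{quote}
{\it A complete self-shrinker on one side of a plane through the origin is that plane, if its second fundamental form grows at most quadratically in the intrinsic distance. This fails for every exponent larger than two.}
\end{quote}
In $\R^{n+1}$, $n\ge3$, the conclusion holds for all exponents below $\frac{3n-4}{2n-3}$. Completeness alone is never enough: for $n\geq 2$, every nonempty open subset of $\R^{n+1}$ contains a complete immersed self-shrinker. The same construction gives complete bounded $\lambda$-hypersurfaces, and complete minimal surfaces in an open hemisphere of $\Sp^3$.
\end{abstract}

\section{Introduction}

The Halfspace Theorem of Hoffman and Meeks \cite{HM} has the following counterpart, proved analytically by Pigola and Rimoldi and with barriers by Cavalcante and Espinar:

\begin{quote}
{\bf Theorem \cite{CE,PR}:} {\it If a properly immersed self-shrinker of $\R^{n+1}$ stays on one side of a hyperplane through the origin, then it coincides with that hyperplane.}
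\end{quote}

Later work has strengthened the conclusion while keeping properness. There are Frankel theorems for pairs of self-shrinkers \cite{IPR,CM2,NZ}; for instance, two properly embedded ones meet in the closed ball of radius $2\sqrt n$ \cite{NZ}. There is also a version for fully nonlinear flows \cite{TZ}.

Less is known when the immersion is only complete. Pigola and Rimoldi \cite{PR} suggested that the theorem should still hold. They proved it when the Gaussian volume of intrinsic balls grows at most quadratically, and also when the second fundamental form is suitably pinched and integrable. Under a linear growth bound on the second fundamental form, the Omori--Yau principle gave them only that the distance to the hyperplane is zero. We show that the full conclusion holds well beyond linear growth, and that it is false without any hypothesis.

\subsection{Self-shrinkers in $\R^{n+1}$}

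Hypersurfaces are smooth, connected, immersed and without boundary, and $n\ge2$. We write $N$ for a unit normal, $A$ for the second fundamental form, $H=\dv_\Sigma N$ for the mean curvature, and $\rho$ for the intrinsic distance to a fixed point $o\in\Sigma$. A {\bf self-shrinker} is a solution of $H=\frac12\ip xN$.

\begin{theorem}\label{Th:Half}
Let $\alpha=2$ if $n=2$, and let $\alpha<\frac{3n-4}{2n-3}$ if $n\ge3$. Let $\Sigma\subset\R^{n+1}$ be a complete self-shrinker such that for each $L>0$ there is $C_L$ with
\begin{equation}\label{Eq:Growth}
|A|\le C_L(1+\rho)^\alpha\quad\text{on }\Sigma\cap\{|x|\le L\}.
\end{equation}
If $\Sigma$ lies in a closed halfspace bounded by a hyperplane $P$ through the origin, then $\Sigma=P$.
\end{theorem}

A proper immersion satisfies \eqref{Eq:Growth} by compactness, so this contains the theorem quoted above. The exponent $3/2$ is allowed in every dimension. In the opposite direction we prove:

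\begin{theorem}\label{Th:Example}
Every nonempty open subset of $\R^{n+1}$ contains a complete noncompact self-shrinker with
\begin{equation}\label{Eq:Curv}
|A|\le C(2+\rho)^2\log^{14}(2+\rho).
\end{equation}
\end{theorem}

Hence properness cannot be dropped from the halfspace theorem or the cylinder theorem of \cite{CE}. {\it For $n=2$, Theorem \ref{Th:Half} holds for an exponent $\alpha$ if and only if $\alpha\le2$.}

\begin{remark}
We leave two questions open. For $n\ge3$ we only locate the critical exponent in the interval $[\frac{3n-4}{2n-3},2]$. Also, our construction does not control self-intersections, so it does not decide whether a complete {\rm embedded} self-shrinker can lie in an open halfspace bounded by $P$.
\end{remark}

\subsection{Self-shrinkers as surfaces of prescribed mean curvature}

The examples use nothing special about the self-shrinker equation.

\begin{theorem}\label{Th:PMC}
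Let $U\subset\R^3$ be open and nonempty, and let $\mathcal H\in C^\infty(U\times\Sp^2)$. Then $U$ contains a complete noncompact oriented surface of genus zero satisfying $H=\mathcal H(x,N)$ and \eqref{Eq:Curv}.
\end{theorem}

For $\mathcal H=0$, complete bounded surfaces were first found by Nadirashvili \cite{Na}. His proof uses the Weierstrass representation, which is not available here. Recall that a $\lambda$-hypersurface is a solution of $H=\frac12\ip xN+\lambda$, where $\lambda\in\R$.

\begin{corollary}\label{Cor}
Every nonempty open subset of $\R^{n+1}$ contains a complete $\lambda$-hypersurface for each $\lambda$, and a complete minimal hypersurface. Every nonempty open subset of the round $\Sp^3$ contains a complete minimal surface.
\end{corollary}

The last assertion answers Choe's question \cite{Ch} whether a complete minimal surface of $\Sp^3$ can miss a great sphere. See \cite{BP} for the known obstructions.

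\begin{remark}
Several tools come from earlier work. Section \ref{Sec:Half} changes the metric by a positive supersolution, as in Fischer-Colbrie \cite{FC}. Lemma \ref{Lem:Vol} is a local relative of the spectral volume comparison of Antonelli and Xu \cite{AX}, and its proof uses a reparametrization like that of \cite{WY}. Section \ref{Sec:PMC} joins sums of Green's functions by small catenoids, as in the doublings of Kapouleas \cite{Ka} and the stackings of Wiygul \cite{Wi}. The forces between necks are those of Traizet \cite{Tr}, the weights on the catenoid are modelled on \cite{MP}, and the splitting of the equation by cutoffs follows \cite{DKW}.
\end{remark}

\section{Some examples}

We collect the barriers and the building blocks used in the proofs.

\subsection{Spherical caps}

On a self-shrinker, $\LL=\Delta-\frac12\ip x{\nabla\,\cdot}$ is symmetric for $d\mu=e^{-|x|^2/4}dv$. For a constant vector $e$ one has (see \cite{CM1})
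\begin{equation}\label{Eq:Id}
\LL\ip xe=-\tfrac12\ip xe,\qquad \LL|x|^2=2n-|x|^2,\qquad \LL\ip Ne=-|A|^2\ip Ne .
\end{equation}
Let $L^2\ge4n+4$ and $t>0$. The zero sets of $w_t=x_{n+1}-t(L^2-|x|^2)$ are spheres through the equator of $\{|x|=L\}$. By \eqref{Eq:Id}, on any self-shrinker
\begin{equation}\label{Eq:Cap}
\LL w_t=-\tfrac12w_t-\tfrac t2\,(L^2+|x|^2-4n)\le-\tfrac12w_t-2t .
\end{equation}
In particular, $x_{n+1}/(L^2-|x|^2)$ has no positive local minimum on $\Sigma\cap\{|x|<L\}$.

\subsection{Catenoids}

Let $\mathcal C=\{(e^{i\vartheta}\cosh\sigma,\sigma)\}\subset\C\times\R$, with ambient coordinates $(z,t)$. Take $\tau>0$, $h\in\R$ and a small $\ell\in\C$. Dilate $\mathcal C$ by $\tau$, apply the smallest rotation taking $\{t=0\}$ to $\{t=\operatorname{Re}\ell z\}$, and raise the result by $h$. We call this catenoid $\mathcal C(\tau,h,\ell)$. Over $\{|z|\ge10\tau\}$ it consists of the two graphs
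\begin{equation}\label{Eq:Ends}
c^\pm=h+\operatorname{Re}\ell z\pm\tau\log\frac{2|z|}\tau
+O\Big(\frac{\tau^3}{|z|^2}+\Big(\frac{\tau^2|\ell|}{|z|}+\tau|\ell|^2\Big)\log\frac{|z|}\tau\Big).
\end{equation}
Each derivative of the error costs a factor $1/|z|$. Indeed, if $\xi$ is the horizontal coordinate before rotating, then
$c^\pm-h-\operatorname{Re}\ell z=\pm\tau\sqrt{1+|\ell|^2}\operatorname{arccosh}(|\xi|/\tau)$ and $z=\xi+O(|\ell|^2|\xi|+|\ell|\tau\log(|\xi|/\tau))$.

Given a tensor $f$ and a scale $r$, let $\|f\|$ be the function whose value at a point is $\sup|f|+r^{1/2}[f]_{1/2}$, computed on the ball of radius $r/10$ about that point. Here $[\,\cdot\,]_{1/2}$ is the H\"older seminorm. On $\mathcal C(\tau,h,\ell)$ the scale is $r=\tau\cosh\sigma$, which is comparable to $|z|$. Let $J=\Delta+|A|^2$ be the Jacobi operator.

\begin{lemma}\label{Lem:Cat}
For $F$ on $\mathcal C$ with $\|F\|\le\cosh^{-1/2}\sigma$ there is a solution $w$ of $Jw=F$, linear in $F$, with $\|\nabla^iw\|\le C\cosh^{3/2-i}\sigma$ for $i\le2$. On this set of functions, $F\mapsto w$ is continuous from $C^0_{loc}$ to $C^2_{loc}$.
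\end{lemma}

\begin{proof}
The Fourier modes in $\vartheta$ must satisfy
$$w_m''+(2\sech^2\sigma-m^2)w_m=F_m\cosh^2\sigma,$$
and the right side is bounded by $B=\cosh^{3/2}\sigma$. The homogeneous solutions are $\tanh\sigma$, $1-\sigma\tanh\sigma$ for $m=0$, and $\sech\sigma$, $\sinh\sigma+\sigma\sech\sigma$ for $|m|=1$. For these modes we impose $w_m(0)=w_m'(0)=0$, and variation of constants gives $|w_m|\le CB$.

For $|m|\ge2$ we have $B''+(2\sech^2\sigma-m^2)B\le-(m^2-\frac72)B$. Solving Dirichlet problems on growing intervals, the maximum principle gives a solution with $|w_m|\le B/(m^2-\frac72)$. It is the only one that is $O(B)$, since a nonzero homogeneous solution grows like $e^{|m\sigma|}$ at one end at least. Now sum over $m$ and apply Schauder estimates. Continuity follows from uniqueness and the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection{Spheres with logarithmic poles}

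On $\Sp^2\subset\R^3$ let $\Gamma(y,q)=-\log|y-q|$, so that $\Delta\Gamma(\cdot,q)=\frac12-2\pi\delta_q$. We use stereographic coordinates $z\in\C$ in which the metric is $(1+|z|^2/4)^{-2}|dz|^2$. In them,
\begin{equation}\label{Eq:Green}
\Gamma(z,z')=-\log|z-z'|+\tfrac12\log(1+|z|^2/4)+\tfrac12\log(1+|z'|^2/4).
\end{equation}
We will surround a pole at $0$ by three poles of the opposite sign, placed at the roots $z_i$ of $Q(z)=z^3+bz-R^3$. When the roots are simple,
\begin{equation}\label{Eq:Triangle}
\sum_i\frac1{z_i}=-\frac{Q'(0)}{Q(0)}=\frac b{R^3},\qquad
\frac1{z_i}-\sum_{j\ne i}\frac1{z_i-z_j}=\frac1{z_i}-\frac{Q''(z_i)}{2Q'(z_i)}=\frac b{z_i(3z_i^2+b)} .
\end{equation}
If $|b|\ll R^2$, the second quantity is about one third of the first. This will make the tilt of the necks contract from one generation to the next.

\section{Proof of Theorem \ref{Th:Half}}\label{Sec:Half}

We may assume that $u=x_{n+1}\ge0$ on $\Sigma$ and that $\alpha>1$. Since $\LL u\le0$, either $u\equiv0$, and then $\Sigma=P$ by completeness, or $u>0$. We suppose $u>0$ and seek a contradiction. Fix $L>|x(o)|$ with $L^2\ge4n+4$, and put
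$$\Sigma_L=\Sigma\cap\{|x|<L\},\qquad T=u/(L^2-|x|^2).$$
We write $B_s(p)$ for intrinsic balls. Taylor's formula along geodesics gives
\begin{equation}\label{Eq:Interp}
|\nabla v(q)|^2\le2Gv(q)\quad\text{if } v\ge0 \text{ and } |\nabla^2v|\le G\text{ on }B_{\sqrt{2v(q)/G}}(q).
\end{equation}

\subsection{Two lemmas}

\begin{lemma}\label{Lem:Low}
There are $c>0$ and $M\ge2$ such that $T\ge c(1+\rho)^{-M}$ on $\Sigma_L$.
\end{lemma}

\begin{proof}
Let $p\in\Sigma_L$. On $B_{4L}(p)$ we have $|\nabla^2u|\le|A|\le G:=C(1+\rho(p))^\alpha$, where $C$ is a large constant. Suppose that $u(p)<G^{-m-2}$, with $m=m(n,L)$ given below. By \eqref{Eq:Interp}, $|\nabla u(p)|$ is small. Let $s\le2L$ be the largest radius such that a neighborhood of $p$ is the graph of a function $U$, with $|DU|<1$, over the disc $D_s\subset P$ centered at the projection of $p$. This graph lies in $B_{3L}(p)$, and
$$\Big(\delta_{ij}-\frac{U_iU_j}{1+|DU|^2}\Big)U_{ij}-\frac12\ip y{DU}+\frac12U=0,\qquad U>0 .$$
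We apply the Harnack inequality \cite[Corollary 9.25]{GT} along chains of $O(\log G)$ balls. It gives $U\le G^mu(p)$ on $D_{(1-G^{-2})s}$, for some $m=m(n,L)$. As $|DU|<1$, we get $U\le(1+2L)G^{-2}$ on $D_s$. Then \eqref{Eq:Interp} gives $|DU|\le\frac12$.

By completeness and the curvature bound, the graph extends to a larger disc. Hence $s=2L$. But then $T$ attains a positive minimum on the part of the graph in $\{|x|<L\}$, contradicting \eqref{Eq:Cap}. So $u(p)\ge G^{-m-2}$.
\end{proof}

From now on $\beta=\frac{n-2}{n-1}$. Note that $\frac{2+\beta}{1+\beta}=\frac{3n-4}{2n-3}$.

\begin{lemma}\label{Lem:Vol}
Let $(\Omega^n,g)$ be a Riemannian manifold, and let $\Phi=e^f\ge1$ satisfy
$$\Delta f+\beta|\nabla f|^2\le\Ric(e,e)\quad\text{for all unit vectors }e .$$
If the ball $\tilde B_s$ of the metric $\Phi^2g$ about $p$ has compact closure, then $\operatorname{vol}_g\tilde B_s\le C(n)\,\Phi(p)^{n-2}s^n$.
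\end{lemma}

\begin{proof}
Let $\varrho$ be the distance from $p$ in $\Phi^2g$. Then $|\nabla\varrho|=\Phi$, and we put $m=\Delta\varrho$. We work along a minimizing geodesic, before the cut locus. Primes denote derivatives in its $g$-arclength, and $e=\nabla\varrho/\Phi$. Since $\nabla^2\varrho(e,\cdot)=d\Phi$,
$$|\nabla^2\varrho|^2\ge2|\nabla\Phi|^2-\Phi'^2+\frac{(m-\Phi')^2}{n-1}.$$
Bochner's formula reads $\Phi^2\Delta f+2|\nabla\Phi|^2=|\nabla^2\varrho|^2+\Phi m'+\Phi^2\Ric(e,e)$. Therefore
$$\Phi m'\le\Phi^2\big(\Delta f-\Ric(e,e)\big)+\beta\Phi'^2-\frac{m^2-2m\Phi'}{n-1}\le-\frac{m^2-2m\Phi'}{n-1}.$$
Put $\nu=\frac2{n-1}$, $y=m\Phi^{-\nu}$, and $S=\int\Phi^{\nu-1}$, integrated from $p$. The last inequality says that $dy/dS\le-y^2/(n-1)$. Hence $y\le(n-1)/S$.

Write $\Phi^2dv_g=\mathcal J\,d\varrho\,d\omega$ in the polar coordinates of $\Phi^2g$. As $\partial_\varrho=\Phi^{-2}\nabla\varrho$, we have
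$$(\log\mathcal J)'=m/\Phi=yS'\le(n-1)S'/S .$$
So $\mathcal J/S^{n-1}$ is nonincreasing, and its limit at $p$ is $\Phi(p)^{n-2}$. Finally $S\le\varrho$, because $\Phi\ge1$ and $\nu\le2$. Integrating $\mathcal J\le\Phi(p)^{n-2}\varrho^{n-1}$ proves the lemma.
\end{proof}

\subsection{An almost lowest point}

Let $a=\frac1{2M}$ and let $r_0$ be large. In the rest of this section, constants are independent of $r_0$ and limits are taken as $r_0\to\infty$. The function
$$T^a+\log\log\log(\rho+r_0)$$
has compact sublevel sets in $\Sigma_L$, so it has a minimum point $p$. Put
$$t=T(p),\quad r=\rho(p)+r_0,\quad K=\log r\,\log\log r,\quad R=\frac{t^{-a}}r,\quad\eta=\frac{2L^2tR^2}{aK}.$$
Comparison with $o$ and Lemma \ref{Lem:Low} give $cr^{-M}\le t\le T(o)$. Hence $c/r\le R\le Cr^{-1/2}$.

By minimality and concavity, $t^a-T^a\le d(p,\cdot)/(rK)$, and so $t-T\le tR\,d(p,\cdot)/(aK)$ on $\Sigma_L$. The function $w=w_t$ equals $(L^2-|x|^2)(T-t)$ on $\Sigma_L$ and is positive elsewhere. With \eqref{Eq:Cap} we obtain
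\begin{equation}\label{Eq:Point}
w(p)=0,\qquad w\ge-\eta\quad\text{and}\quad\LL w\le-t\quad\text{on }B_{2R}(p).
\end{equation}
On this ball $|\nabla w|\le C$, and both $|A|$ and $|\nabla^2w|$ are at most $G:=Cr^\alpha$. Note that $RG\to\infty$.

Let $b=\beta+2\varepsilon$, where $\varepsilon$ is chosen as follows. If $n=2$, then $\varepsilon=1/\log r$. If $n\ge3$, then $\varepsilon\in(0,\frac12)$ is a constant so small that $\alpha(1+b)<2+b$. Since $a\le\frac14$ and $b\le2$, in both cases
\begin{equation}\label{Eq:Key}
\frac{\eta G}b\,(RG)^b\le\frac{C\,t^{1-2a-ab}\,r^{\alpha(1+b)-2-b}}{bK}\longrightarrow0 .
\end{equation}
For $n=2$ this uses $r^b=e^2$ and $bK=2\log\log r$. In particular $\eta G\to0$.

\subsection{A conformal metric}

Let $v=w+\eta$. For a small constant $\kappa>0$ put $\delta=\kappa^2/G$ and
$$\Omega=\{q\in B_R(p):v(q)<\delta\}.$$
By \eqref{Eq:Interp}, $|\nabla v|\le\sqrt2\kappa$ on $\Omega$. The ambient gradient $Dw=e_{n+1}+2tx$ has length at least $1$, and it varies by at most $2tR$ on $B_R(p)$. So the constant vector $e=Dw(p)/|Dw(p)|$ has tangential part of length at most $2\kappa$ on $\Omega$. By \eqref{Eq:Id}, the function $\omega=\log|\ip Ne|$ satisfies
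$$|\nabla\omega|\le4\kappa|A|,\qquad\Delta\omega=-|A|^2-|\nabla\omega|^2+\tfrac12\ip x{\nabla\omega}\le-|A|^2+C .$$
With $\Lambda=\log^2r$, define on $\Omega$
$$h=\frac1b\log\Big(1+\frac{bv}\eta\Big),\qquad f=1+h+3\omega-\Lambda|x-x(p)|^2,\qquad\Phi=e^f .$$
Since $\Lambda R\to0$ and $\kappa$ is small, $\Phi\ge e^h\ge1$. Also, $\Phi\le e^3$ where $v\le2\eta$.

We check the hypothesis of Lemma \ref{Lem:Vol}. From \eqref{Eq:Point} we have $\Delta v\le C|\nabla v|$, so
$$\Delta h\le-b|\nabla h|^2+C|\nabla h|\le-(\beta+\varepsilon)|\nabla h|^2+C/\varepsilon .$$
Next, $\Delta|x-x(p)|^2\ge2n-CR\ge n$, and
$$\beta|\nabla f|^2\le(\beta+\varepsilon)|\nabla h|^2+\Big(\beta+\frac{\beta^2}\varepsilon\Big)\big(12\kappa|A|+2\Lambda R\big)^2 .$$
The coefficient $\beta+\beta^2/\varepsilon$ does not depend on $r$; it vanishes for $n=2$. So we can fix $\kappa$ such that the last term is at most $|A|^2+1$. Adding up,
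$$\Delta f+\beta|\nabla f|^2\le-2|A|^2+C\log r-n\Lambda\le-2|A|^2-\Lambda .$$
By the Gauss equation, $\Ric\ge-|H||A|-|A|^2\ge-2|A|^2-C$. Thus the hypothesis holds.

A curve from $p$ that leaves $\Omega$ has $\Phi^2g$-length at least $R$. This is clear if it reaches $\partial B_R(p)$. Otherwise it runs from $\{v=\delta/2\}$ to $\{v=\delta\}$, and $|\nabla v|\le1$ along it. Its length is then at least $\frac\delta2\big(\frac{b\delta}{2\eta}\big)^{1/b}$, which exceeds $R$ by \eqref{Eq:Key}. So $\tilde B_{R/2}$ has compact closure in $\Omega$, and Lemma \ref{Lem:Vol} gives
\begin{equation}\label{Eq:Vol}
\mu(\tilde B_{R/2})\le CR^n .
\end{equation}

\subsection{The contradiction}

Let $z=(\eta-w)_+$, $k=\lceil\log r\rceil$, and $I(s)=\int_{\tilde B_s}z^{2k}d\mu$. On $\{z>0\}\cap\Omega$ we have $z\le2\eta$, $\Phi\le e^3$ and $\LL z\ge t\ge tz/(2\eta)$. For a Lipschitz function $\xi$ with compact support in $\Omega$, multiply by $\xi^2z^{2k-1}$ and integrate by parts. This gives
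$$\frac t{2\eta}\int\xi^2z^{2k}d\mu\le\frac1{2k-1}\int|\nabla\xi|^2z^{2k}d\mu .$$
Take $\xi=1$ on $\tilde B_s$ and $\xi=0$ outside $\tilde B_{s+R/4k}$, with $|\nabla\xi|\le4k\Phi/R$. Then
$$I(s)\le\frac{C\eta k}{tR^2}\,I\Big(s+\frac R{4k}\Big)\le\frac C{\log\log r}\,I\Big(s+\frac R{4k}\Big).$$
Iterating $k$ times and using \eqref{Eq:Vol}, we find $I(R/4)\le(C/\log\log r)^k(2\eta)^{2k}R^n$.

On the other hand, $|w|\le\eta/2$ on $B_{c\eta}(p)$. This ball lies in $\tilde B_{R/4}$, and its measure is at least $c'\eta^n$ because $\eta G\to0$. So $I(R/4)\ge c'(\eta/2)^{2k}\eta^n$. Since $R/\eta\le r^{M+2}$, we conclude that
$$c'\le\Big(\frac{16C}{\log\log r}\Big)^{k}r^{n(M+2)}\longrightarrow0 .$$
This contradiction proves Theorem \ref{Th:Half}.\qed

\section{Proof of Theorem \ref{Th:PMC}}\label{Sec:PMC}

This section does not use the notation of the previous one. After a translation and a dilation, $U$ contains the ball $\{|x|\le e\}$, and $|\mathcal H|\le\frac1{10}$ there. The map $(y,t)\mapsto e^ty$ sends $\Sp^2\times[-1,1]$ conformally into this ball. We compute $H$ and $N$ in the product metric, so the equation becomes
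\begin{equation}\label{Eq:PMC}
H=\hh(y,t,N):=e^t\mathcal H-2\ip N{\partial_t}.
\end{equation}
It is enough to prove completeness and \eqref{Eq:Curv} in the product metric. For $\epsilon=\pm1$, the graph of $u$ with normal close to $\epsilon\partial_t$ has $H=-\epsilon\dv\big(\nabla u/\sqrt{1+|\nabla u|^2}\big)$. Moreover,
\begin{equation}\label{Eq:Sign}
\tfrac32\le-\epsilon\,\hh(y,t,\epsilon\partial_t)\le\tfrac52 .
\end{equation}

The surface will be a tree of \emph{sheets} joined by catenoidal \emph{necks}. Each sheet is a graph over $\Sp^2$ minus many small discs. The heights gained from one generation to the next will be summable, while the distances between consecutive necks will not.

\subsection{The unknowns}

The root has generation $k_0$, a large integer. For generation $k\ge k_0$ put
$$\Lg=\log k,\qquad s=s_k=k^{-1/2}\Lg^{-2},\qquad R=R_k=s\Lg^{-3},\qquad r_1=s^{7/5},\qquad r_2=s^{4/3}.$$
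Thus $s^2\ll r_1\ll r_2\ll R\ll s$, and each of these changes by a factor $1+O(1/k)$ from $k$ to $k+1$. On the sphere, $\|\cdot\|$ is taken at scale $r_1$. Constants do not depend on $k$, $k_0$ or the unknowns. The symbol $o(1)$ is uniform as $k\to\infty$.

For each $k$ fix a maximal $s$-separated subset of $\Sp^2$ containing the north pole $q_0$. Let $Z_0\ni q_0,Z_1,\dots,Z_{N_k}$ be its Voronoi cells. Each cell contains a disc of radius $s/2$ and lies in the concentric closed disc of radius $s$. For $j\ge1$ let $q_j$ be the unit vector in the direction of $\int_{Z_j}y\,dy$. Then
\begin{equation}\label{Eq:Cells}
\Big|\int_{Z_j}(y-q_j)\,dy\Big|\le Cs^4,\qquad q_j\in Z_j,\qquad\operatorname{dist}(q_j,\partial Z_j)\ge cs .
\end{equation}
For the last two facts, note that $Z_j$ is an intersection of hemispheres $\{\ip ye\ge0\}$, and that $\int_{Z_j}\ip ye\,dy\ge cs^3$ for each of them.

A sheet of generation $k$ has one child for each $j=1,\dots,N_k$. Unless it is the root, it has three further children. Each child is joined to it by a neck of generation $k$. This defines the tree.

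The unknowns are a function $E$ on $\Sp^2$ for each sheet and a function $F$ on $\mathcal C$ for each neck. We require
\begin{gather}
\|E\|\le C_1,\qquad\int_{Z_j}E\ge|Z_j|,\qquad\Big|\int_{Z_j}E(y)(y-q_j)\,dy\Big|\le s^4\Lg^2\quad(1\le j\le N_k),\label{Eq:E}\\
\|F\|\le\Lg^7\Big(\frac{r_1}{s^2\cosh\sigma}\Big)^{1/2}.\label{Eq:F}
\end{gather}
Here $C_1\geq2$ is an absolute constant, fixed in Lemma \ref{Lem:Self}. Let $\mathcal K$ be the set of all such families. It is convex and contains the family $E\equiv2$, $F\equiv0$. It is compact in the product of the topologies of locally uniform convergence. We now build a surface from each element of $\mathcal K$, starting at the root.

\subsection{The sheets}

A sheet of generation $k>k_0$ receives from its parent a height $t_0$, a weight $\tau_0$ and a tilt $\ell_0\in\C$, with
\begin{equation}\label{Eq:Data}
\tfrac1{10}s_{k-1}^2\le\tau_0\le C_1s_{k-1}^2,\qquad|\ell_0|\le s_{k-1}\log^2(k-1).
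\end{equation}
For the root we set $t_0=\tau_0=0$ and omit everything that concerns $\ell_0$ and the points $q_i'$ below. Define
$$\tau'=\frac{s_k^2}{s_{k-1}^2}\,\tau_0,\qquad m=\int_{Z_0}E+2\pi(\tau_0-3\tau'),\qquad2\pi\tau_j=\int_{Z_j}E+\frac m{N_k}.$$
In the stereographic chart centered at $q_0$, let $q_1',q_2',q_3'$ be the roots of $z^3+bz-R^3$, with $b$ to be chosen. Put
\begin{gather*}
\psi=\sum_{j\ge1}\tau_j\Gamma(\cdot,q_j)-\frac1{2\pi}\int_{\Sp^2}\Gamma(\cdot,y)E(y)\,dy,\\
\varphi=\text{const}+\psi+\tau'\sum_{i=1}^3\Gamma(\cdot,q_i')-\tau_0\Gamma(\cdot,q_0).
\end{gather*}
We have $2\pi(\sum\tau_j+3\tau'-\tau_0)=\int E$. Therefore $\Delta\varphi=E$ away from the poles.

For a pole $q$, let $\varphi^q$ be $\varphi$ with the term of $q$ removed. The constant is fixed by $\varphi^{q_0}(q_0)=t_0$. Let $O_q$ be the smallest rotation taking $q_0$ to $q$, or a fixed half-turn if $q=-q_0$. It carries the chart at $q_0$ to a chart $z$ centered at $q$. In that chart, define the \emph{tilt} $\ell(q)=2\partial_z\varphi^q(0)$.

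\begin{lemma}\label{Lem:Sheet}
There is a unique $b$ with $\ell(q_0)=\ell_0$, and $b=o(R^2)$. For this $b$, every pole $q\neq q_0$ has weight in $[s^2/10,C_1s^2]$ and satisfies $|\ell(q)|\le s\Lg^2$. At a point whose nearest pole is $q$, at distance $\varrho$,
\begin{equation}\label{Eq:Phi}
|\varphi^q-t_0|\le Cs^2\Lg^2,\qquad|\nabla\varphi|\le C\Big(\frac{s^2}\varrho+s\Lg\Big),\qquad\|\nabla^2\varphi^q\|\le C\Lg^6 .
\end{equation}
\end{lemma}

\begin{proof}
The bounds on the weights follow from \eqref{Eq:E}, \eqref{Eq:Data} and $m/N_k=O(s^4)$. Write
$$\psi=\sum_{j\ge1}\psi_j-\frac1{2\pi}\int_{Z_0}\Gamma(\cdot,y)E\,dy+\frac m{2\pi N_k}\sum_{j\ge1}\Gamma(\cdot,q_j),$$
where $\psi_j=\frac1{2\pi}\int_{Z_j}\big(\Gamma(\cdot,q_j)-\Gamma(\cdot,y)\big)E\,dy$. At distance $d\ge10s$ from $q_j$, Taylor's formula and \eqref{Eq:E} give
$$|\psi_j|\le C\Big(\frac{s^4\Lg^2}d+\frac{s^4}{d^2}\Big),\qquad|\nabla\psi_j|\le\frac{Cs^3}{d^2}.$$
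At most $Cd^2/s^2$ cells lie within distance $2d$ of a point. So the distant $\psi_j$ add up to $O(s^2\Lg^2)$, with gradient $O(s\Lg)$. The remaining terms are $O(s^2\Lg)$, with gradient $O(s)$, apart from the pole in the cell of the point itself. Thus
\begin{equation}\label{Eq:Psi}
|\psi-\tau_j\Gamma(\cdot,q_j)|\le Cs^2\Lg^2,\qquad|\nabla(\psi-\tau_j\Gamma(\cdot,q_j))|\le Cs\Lg\qquad\text{on }Z_j,
\end{equation}
where the subtracted term is absent for $j=0$.

The function $\psi$ does not depend on $b$. By \eqref{Eq:Green} and \eqref{Eq:Triangle},
$$\ell(q_0)=\tau'b/R^3+2\partial_z\psi(0).$$
This determines $b$, and $\tau'|b|/R^3\le|\ell_0|+Cs\Lg$. Hence $|b|\le CR^2/\Lg$, and the points $q_i'$ lie within $o(R)$ of the cube roots of $R^3$. The second identity in \eqref{Eq:Triangle} and the bound $|\tau_0-\tau'|\le Cs^2/k$ now give
$$|\ell(q_i')|\le\Big(\frac13+o(1)\Big)\frac{\tau'|b|}{R^3}+\frac{Cs^2}{kR}+Cs\Lg\le\Big(\frac13+o(1)\Big)|\ell_0|+Cs\Lg\le s\Lg^2 .$$
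For $j\ge1$, \eqref{Eq:Psi} gives $|\ell(q_j)|\le Cs\Lg\le s\Lg^2$.

The first two bounds in \eqref{Eq:Phi} also follow from \eqref{Eq:Psi}. For the third, consider the potential of $E$. Schauder estimates at scale $r_1$ and direct integration at larger distances bound $\|\nabla^2\cdot\|$ of it by $C\Lg$. The poles other than $q$ contribute at most $C\Lg+Cs^2/R^2\le C\Lg^6$.
\end{proof}

\subsection{The necks}

Let $q\ne q_0$ be a pole with weight $\tau$ and tilt $\ell$. In the coordinates $(z,t)$ centered at $q$ we place the catenoid
$$\mathcal C(\tau,h,\ell),\qquad h=\varphi^q(q)+\tau\log(2/\tau).$$
The child at $q$ receives the weight $\tau$, the tilt $\ell$ and the height $h+\tau\log(2/\tau)$. By Lemma \ref{Lem:Sheet} these data satisfy \eqref{Eq:Data}, so the recursion continues. The child's sphere is placed by $O_q$, followed by the rotation that placed the parent. Thus the child's pole $q_0$ lies over $q$, and the two charts agree.

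The heights of parent and child differ by at most $Cs^2\Lg^2=C/(k\log^2k)$. This is summable, so for large $k_0$ the whole construction stays in $|t|<1$.

Let $c=c^-$ on the parent and $c=c^+$ on the child. Our choices make the constant, linear and logarithmic terms of $\varphi$ and $c$ agree. The error in \eqref{Eq:Ends} is $o(r_1^2)$ for $|z|$ comparable to $r_1$. So by \eqref{Eq:Phi}, on both sheets,
\begin{equation}\label{Eq:Match}
\|\nabla^i(\varphi-c)\|\le C\Lg^6r_1^{2-i}\qquad(i\le2,\quad r_1/2\le|z|\le3r_1).
\end{equation}

Orient the sheets of generation $k$ by the sign $\epsilon=(-1)^k$. Each catenoid then has a Euclidean unit normal $\nu$ compatible with both of its sheets; write $\nu_t=\ip\nu{\partial_t}$. Let $V$ interpolate, by a cutoff in $|z|/r_1$, between $\nu$ on $\{|z|\le r_1/4\}$ and $\partial_t/\nu_t$ on $\{|z|\ge r_1/2\}$. Then $\ip V\nu=1$ and $|\nabla^iV|\le Cr^{-i}$, where $r=\tau\cosh\sigma$. Regard $F$ as a function on this catenoid. By \eqref{Eq:F} and Lemma \ref{Lem:Cat}, after rescaling, we obtain $w$ with
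\begin{equation}\label{Eq:W}
Jw=F,\qquad\|\nabla^iw\|\le C\Lg^7r_1^{1/2}r^{3/2-i}\qquad(i\le2).
\end{equation}

For each neck take three cutoffs in $|z|$, obtained by scaling fixed profiles:
\begin{itemize}
\item $\chi=0$ for $|z|\le r_1$ and $\chi=1$ for $|z|\ge2r_1$;
\item $\theta=1$ for $|z|\le3r_1$ and $\theta=0$ for $|z|\ge4r_1$;
\item $\zeta=1$ for $|z|\le r_2$ and $\zeta=0$ for $|z|\ge2r_2$.
\end{itemize}
The \emph{neck piece} is the set of points $X+wV$, with $X$ in the part $\{|z|\le r_1\}$ of the catenoid. The \emph{sheet piece} is the graph, over $\Sp^2$ minus the discs $\{|z|<r_1\}$, of
$$u=\varphi+\sum_{\text{adjacent necks}}\Big((1-\chi)(c-\varphi)+\zeta\,\frac w{\nu_t}\Big).$$
Functions pass between the catenoid and the sphere by vertical projection. The terms of the sum have disjoint supports. The pieces fit together into a connected, oriented, immersed $C^{2,1/2}$ surface $\Sigma$ of genus zero without boundary.

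\subsection{The fixed point}

Away from the necks put $\chi=1$ and $\theta=\zeta=0$. Define on $\Sigma$
$$\Theta=H-\hh+\epsilon\chi E+\zeta F .$$
We define new unknowns, extended by zero, by
$$\hat E=\epsilon(1-\theta)\Theta,\qquad\hat F=\theta\,\Theta .$$
Note that $\chi=1$ where $\theta\ne1$, and $\zeta=1$ where $\theta\neq0$. So if $\hat E=E$ and $\hat F=F$ on all sheets and necks, then $\epsilon\chi E+\zeta F=\Theta$. In that case $\Sigma$ solves \eqref{Eq:PMC}.

\begin{lemma}\label{Lem:Self}
For a suitable $C_1$ and all large $k_0$, the map $(E,F)\mapsto(\hat E,\hat F)$ sends $\mathcal K$ continuously into itself.
\end{lemma}

\begin{proof}
Error terms are measured in $\|\cdot\|$.

\emph{Neck pieces.} The catenoid is minimal and $\ip V\nu=1$. By Taylor's formula at scale $r$ and \eqref{Eq:W}, the Euclidean mean curvature of $X+wV$ is
$$-Jw+O\big(r^{-1}(\Lg^7r_1^{1/2}r^{1/2})^2\big)=-F+O(\Lg^{14}r_1).$$
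The product metric differs from the Euclidean one by $O(|z|^2)$, and $\|A\|\le C/r$. So passing to the product metric changes $H$ by $O(r)$. Hence $\Theta=-\hh+o(1)$ and $\|\Theta\|\le C$.

\emph{Sheet pieces.} By \eqref{Eq:Phi}, \eqref{Eq:Match} and \eqref{Eq:W}, we have $\|\nabla u\|\le Cs^{3/5}$ and $\|\nabla^2u\|\le Cs^{-4/5}$. Therefore
$$H=-\epsilon\Delta u+O(s^{2/5}).$$
For $r_1\le|z|\le2r_2$, the slope of the catenoid and $r|A|$ are $O(s^{3/5})$, while $r^{i-2}\|\nabla^iw\|\le C\Lg^7$. It follows that $\epsilon\Delta(w/\nu_t)=Jw+O(s^{3/5}\Lg^7)$. The derivatives of $\zeta$ contribute $O(\Lg^7(r_1/r_2)^{1/2})=O(\Lg^7s^{1/30})$. Since $\Delta\varphi=E$, we obtain
\begin{equation}\label{Eq:Theta}
\Theta=-\hh-\epsilon(1-\chi)E-\epsilon\Delta\big((1-\chi)(c-\varphi)\big)+o(1).
\end{equation}

\emph{The bound on $\hat F$.} By \eqref{Eq:Match} and \eqref{Eq:Theta}, $\|\Theta\|\le C\Lg^6$ everywhere. On the support of $\theta$, the right side of \eqref{Eq:F} is at least $c\Lg^7$. So $\hat F$ satisfies \eqref{Eq:F}.

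\emph{The bounds on $\hat E$.} Put $f(y)=-\epsilon\,\hh(y,t_0,\epsilon\partial_t)$. By \eqref{Eq:Theta},
$$\hat E=(1-\theta)(f+o(1)).$$
By \eqref{Eq:Sign}, $\|\hat E\|$ is then bounded, for large $k_0$, by a constant depending only on the profile of $\theta$. We take $C_1$ to be this constant. Also $\int_{Z_j}\hat E\ge(\frac32-o(1))|Z_j|\geq|Z_j|$.

It remains to bound the moment of $\hat E$ on $Z_j$, $j\ge1$. By \eqref{Eq:Cells}, subtracting the constant $f(q_j)$ changes it by $O(s^4)$. The disc $\{|z|\le2r_2\}$ about $q_j$ contributes $O(r_2^3)=O(s^4)$. On the rest of $Z_j$ we have $u=\varphi$ and $\varrho\geq c|y-q_j|$, and \eqref{Eq:Phi} gives $|\nabla\varphi||\nabla^2\varphi|\le C$. There,
$$|\hat E-f(q_j)|\le C\big(s+|\varphi-t_0|+|\nabla\varphi|+|\nabla\varphi|^2|\nabla^2\varphi|\big)\le C\Big(\frac{s^2}{|y-q_j|}+s\Lg\Big).$$
Multiplying by $|y-q_j|$ and integrating gives $O(s^4\Lg)$. So the moment is at most $s^4\Lg^2$, and $\hat E$ satisfies \eqref{Eq:E}.

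\emph{Continuity.} Each $\hat E$ and $\hat F$ depends on only finitely many unknowns. Under the bound \eqref{Eq:E}, uniform convergence of $E$ implies $C^2$ convergence of its potential. Hence the weights, the poles, the tilts, the heights and the rotations vary continuously, one generation after another. So does $w$, in $C^2_{loc}$, by Lemma \ref{Lem:Cat}. The continuity of $\hat E$ and $\hat F$ follows.
\end{proof}

By the Schauder--Tychonoff theorem, the map has a fixed point in $\mathcal K$. The corresponding surface $\Sigma$ solves \eqref{Eq:PMC}, and it is smooth by elliptic regularity.

\subsection{Completeness and curvature}

Take the base point in the root. A curve from it to a piece of generation $k$ must cross a sheet of each generation $j$ with $k_0<j<k$, from the neck of its parent to the neck of a child. Each such crossing has length at least $R_j/2$. Now let constants depend on $k_0$. On the pieces of generation $k$ we get
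$$2+\rho\ge2+\frac12\sum_{k_0<j<k}\frac1{j^{1/2}\log^5j}\ge\frac{c\,k^{1/2}}{\log^5k}.$$
Each generation consists of finitely many compact pieces. So closed intrinsic balls are compact, and $\Sigma$ is complete and noncompact. Finally, on generation $k$ the estimates above give
$$|A|\le Cs_k^{-2}=Ck\log^4k\le C(2+\rho)^2\log^{14}(2+\rho).$$
This proves Theorem \ref{Th:PMC}.\qed

\section{Proof of Theorem \ref{Th:Example} and Corollary \ref{Cor}}

We treat together the equations
$$H=\tfrac\kappa2\ip xN+\lambda,\qquad\kappa\in\{0,1\},\quad\lambda\in\R .$$
For $n=2$, Theorem \ref{Th:PMC} applies directly. Let $n\ge3$. The equations are invariant under rotations, so we may assume that the given open set contains a point of $\R^2\times\{0\}\subset\R^2\times\R^{n-1}$. We can then choose a small ball $U$, with closure in $\{x_3>0\}\subset\R^3$, such that the image of $U\times\Sp^{n-2}$ under
$$(x,\omega)\longmapsto(x_1,x_2,x_3\,\omega)$$
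lies in that open set. Let $\Sigma\subset U$ be given by Theorem \ref{Th:PMC} for
$$\mathcal H(x,N)=\tfrac\kappa2\ip xN+\lambda-(n-2)\frac{N_3}{x_3}.$$
The image of $\Sigma\times\Sp^{n-2}$ is an immersed hypersurface with normal $(N_1,N_2,N_3\,\omega)$. Its principal curvatures are those of $\Sigma$, together with $N_3/x_3$ counted $n-2$ times. Hence it solves the required equation. Its metric $g_\Sigma+x_3^2\,g_{\Sp^{n-2}}$ is complete, and \eqref{Eq:Curv} persists because $x_3$ is bounded below. This proves Theorem \ref{Th:Example} and the first assertion of Corollary \ref{Cor}.

In a stereographic chart, the metric of $\Sp^3$ is $e^{2\phi}|dx|^2$. A surface is minimal for this metric exactly when $H=-2\ip{D\phi}N$. Theorem \ref{Th:PMC}, applied in a small ball of the chart, gives the last assertion.\qed

\end{document}
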